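\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sS}{\mathcal S}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ho}{\hat\omega}
\newcommand{\na}{\nabla}
\newcommand{\avg}{\operatorname*{avg}}
\renewcommand{\Re}{\operatorname{Re}}

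\begin{document}
\title{Constant scalar curvature K\"ahler metrics on log terminal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite energy minimizer of the Mabuchi functional on a compact K\"ahler klt pair is a singular K\"ahler metric of constant scalar curvature. No smoothing and no special resolution is assumed to exist. Where the pair has simple normal crossings, the metric has cone singularities and H\"older continuous coefficients. As an application, coercivity of the Mabuchi functional implies the existence of such a metric on every klt pair.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The search for K\"ahler metrics of constant scalar curvature (cscK metrics) is guided by a variational principle: they should be the minimizers of the Mabuchi functional. On compact K\"ahler manifolds, Chen and Cheng \cite{CC1,CC2} proved that coercivity of this functional implies existence, and that all minimizers of finite energy are smooth. The second statement had been shown in \cite{BDL} for classes already containing a cscK metric. Birational geometry and moduli theory ask for the same results on pairs with Kawamata log terminal (klt) singularities, where the K\"ahler-Einstein case is well understood \cite{EGZ,BBEGZ}.

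For cscK metrics only special cases have been settled. Zheng \cite{Zhe} treated cone singularities along a smooth divisor in a manifold. Pan, T\^o and Trusiani \cite{PTT} proved existence under coercivity on log terminal varieties with a $\mathbb Q$-Gorenstein smoothing. Boucksom, Jonsson and Trusiani \cite{BJT} showed that coercivity passes to resolutions of Fano type, extending work of Sz\'ekelyhidi \cite{Sz}, and Pan and T\^o \cite{PT} obtained singular cscK metrics when such a resolution exists. These hypotheses make it possible to approximate by smooth problems whose functionals are convex, or nearly so, along geodesics. On a general resolution, the exceptional divisors of positive discrepancy contribute a twisting term of the wrong sign. To our knowledge the general case has remained open, and the purpose of this paper is to settle it.

Let $(X,D)$ be a klt pair, where $X$ is a connected compact normal K\"ahler space of dimension $n\ge2$ and $D$ is an effective $\mathbb Q$-divisor. Put $X^\circ=X_{\rm reg}\setminus\operatorname{Supp}D$. A smooth hermitian metric on $K_X+D$ determines a volume form $\mu$ on $X^\circ$ of finite mass, which we normalize to be $1$. Its Ricci form $\chi$ extends to a smooth form on $X$. For a K\"ahler form $\omega_X$ we write
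$$V=\int_X\omega_X^n,\qquad \bar S=\frac nV\int_X\chi\wedge\omega_X^{n-1},\qquad \omega_\varphi=\omega_X+\ddb\varphi .$$
The cscK equation on $X^\circ$ is the system
\begin{equation}\label{eqn:cscK}
\omega_\varphi^n=Ve^F\mu,\qquad \Delta_{\omega_\varphi}F=\tr_{\omega_\varphi}\chi-\bar S .
\end{equation}
On the space $\cE(X,\omega_X)$ of finite energy potentials, the Mabuchi functional is
$$\cM(\varphi)=\Ent_\mu\Big(\frac{\omega_\varphi^n}V\Big)+\frac{\bar S}{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega_X^{n-j}-\frac1V\sum_{j=0}^{n-1}\int_X\varphi\,\chi\wedge\omega_\varphi^j\wedge\omega_X^{n-1-j}.$$
Here $\Ent_\mu(\nu)=\int\log(d\nu/d\mu)\,d\nu$, and $\Ent_\mu(\nu)=+\infty$ if $\nu$ is not absolutely continuous.

\begin{defn}
We call $\omega_\varphi$ a singular cscK metric if $\varphi$ is a bounded $\omega_X$-psh function, $\omega_\varphi$ is a smooth K\"ahler metric on $X^\circ$, and \eqref{eqn:cscK} holds there with $F$ bounded.
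\end{defn}

The main theorem is the regularity of minimizers.

\begin{theorem}\label{thm:1}
If $\varphi\in\cE(X,\omega_X)$ minimizes $\cM$, then $\omega_\varphi$ is a singular cscK metric.
\end{theorem}

We can also describe the metric along $D$. Let $X_{\rm snc}$ be the open set where $X$ is smooth and $D$ has simple normal crossing support. Near a point of $X_{\rm snc}$ we have $D=\sum_{j=1}^m(1-\beta_j)\{z_j=0\}$ with $\beta_j\in(0,1)$, and the model cone metric is
$$\omega_\beta=\sum_{j\le m}\beta_j^2|z_j|^{2\beta_j-2}\sqrt{-1}dz_j\wedge d\bar z_j+\sum_{j>m}\sqrt{-1}dz_j\wedge d\bar z_j .$$
Let $C^{0,\alpha}_\beta$ and $C^{2,\alpha}_\beta$ be the associated H\"older spaces of \cite{Do} and \cite[Section 2]{GS}.

\begin{theorem}\label{thm:2}
Let $\varphi$ be as in Theorem \ref{thm:1}. Near each point of $X_{\rm snc}$ there are $C,\alpha>0$ such that $C^{-1}\omega_\beta\le\omega_\varphi\le C\omega_\beta$ and $\varphi,F\in C^{2,\alpha}_\beta$.
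\end{theorem}

\begin{remark}
(1) The identity $\chi=\ric(\mu)$ is not used in the proofs. Both theorems hold for the system \eqref{eqn:cscK} with any real $(1,1)$-form $\chi$ having smooth local potentials on $X$. Thus they cover the twisted cscK equation with a twisting form of arbitrary sign.

(2) Only the data in Section \ref{sec:res} are used. In particular, when $X$ is smooth the coefficients of $D$ may be real.
\end{remark}

Let $I(\varphi)=V^{-1}\int_X\varphi\,(\omega_X^n-\omega_\varphi^n)$. The functional $\cM$ is \emph{coercive} if $\cM\ge cI-C$ on $\cE(X,\omega_X)$ for some $c,C>0$. Theorem \ref{thm:1} removes the additional hypotheses on the singularities from the cscK existence theorems of \cite{PTT,PT}.

\begin{corr}\label{cor:1}
If $\cM$ is coercive, then $[\omega_X]$ contains a singular cscK metric that minimizes $\cM$. The same holds whenever $\cM$ has a minimizing sequence with $I$ bounded, for instance when $\cM$ is invariant under a group of automorphisms and coercive modulo that group.
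\end{corr}

For $X$ smooth and $D$ with simple normal crossings, Theorem \ref{thm:2} shows that this is a cscK cone metric, as obtained in \cite{Zhe} for a smooth divisor. We also get an unconditional statement on minimal models.

\begin{corr}\label{cor:2}
Suppose $K_X+D$ is nef and $(K_X+D)^n>0$. For every K\"ahler form $\omega_0$ and all small $\varepsilon>0$, the class $c_1(K_X+D)+\varepsilon[\omega_0]$ contains a singular cscK metric.
\end{corr}

The proof uses neither a continuity method nor geodesics. By \cite{BJ}, the energy part of $\cM$ is the derivative of the energy of a measure with respect to the K\"ahler class. We replace this derivative by a difference quotient with step $t$. Up to a term that selects the given minimizer, the Euler-Lagrange equation becomes
\begin{equation}\label{eqn:model}
(\omega-t\ric(\omega))^n=c_t\,\omega^n .
\end{equation}
This is a pair of Monge-Amp\`ere equations, related to the Ricci iteration \cite{Ru,Zha} and to coupled K\"ahler-Einstein metrics \cite{HW}, and pluripotential theory solves it directly on the singular space. The uniform and integral estimates of \cite{CC1} can be adapted to it. Their gradient estimate does not carry over, because differentiating \eqref{eqn:model} brings in the full curvature tensor.

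At this point our argument resembles the one behind the conical Schauder estimates of Guo and Song \cite{GS}, which build on the perturbation method of Wang \cite{Wa}. They do not differentiate the given equation. They compare its solution with harmonic functions, and estimate those by the Bochner formula on smooth approximating metrics. We treat the local Ricci potential of \eqref{eqn:model} in a similar way. The new feature is that the Ricci curvature in the Bochner formula is the complex Hessian of the very function being approximated, so the comparison must come with a rate. The rate is given by Lemma \ref{lem:defect}. For Theorem \ref{thm:2} we borrow from \cite{GS} the iteration over shrinking neighborhoods recentered on the strata of the divisor, and we conclude with their Schauder estimates.

\section{Preliminaries}

In this section we fix notation and state the known results that will be used.

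\subsection{Notations}
For a K\"ahler metric $g$, identified with its K\"ahler form, we write $\Delta_gu=g^{i\bar j}u_{i\bar j}$ and $\langle\na u,\na v\rangle=\Re\, g^{i\bar j}u_iv_{\bar j}$. We put $|\na^2u|^2=|\na\na u|^2+|\na\bar\na u|^2$, and $\dv_g\xi=\Re\,\na_i\xi^i$ for a $(1,0)$ vector field $\xi$. Constants $C,c>0$ do not depend on the parameter $t$ unless they carry the subscript $t$.

\subsubsection{The resolution}\label{sec:res}
Let $\pi:Y\to X$ be a log resolution obtained by blow-ups, which is an isomorphism over $X_{\rm snc}$ \cite{BM}. We work on $Y$, put $\theta=\pi^*\omega_X$, and keep the names $\mu,\chi$ for the pull-backs. Then $-C\theta\le\chi\le C\theta$. The complement of $\pi^{-1}(X^\circ)$ is a simple normal crossing divisor $\sS=\bigcup\sS_i$, with defining sections $|s_i|\le1$, and
$$\mu=\prod_i|s_i|^{2a_i}\,\Omega,\qquad a_i>-1,$$
for a smooth volume form $\Omega$. So $\mu$ has $L^p$ density for some $p>1$. Let $Z\subset\sS$ be the exceptional divisor, so that $Y\setminus Z=X_{\rm snc}$. If $\sS_i\not\subset Z$, then $a_i=\beta_i-1<0$. For suitable hermitian metrics and $b_i>0$, the function $\rho=\sum_{\sS_i\subset Z}b_i\log|s_i|^2\le0$ satisfies
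$$\theta+\ddb\rho=\omega_Y\quad\text{on }Y\setminus Z,$$
where $\omega_Y$ is a K\"ahler form on $Y$.

Put $\sigma=\chi-\theta$ and fix $A\ge1$ with $-A\theta\le\sigma\le A\theta$. For small $t>0$, the form
$$\theta_t=\theta-t\sigma$$
is the pull-back of a K\"ahler form on $X$, and $\theta/2\le\theta_t\le2\theta$. We write $V_t=\int\theta_t^n$.

\subsubsection{Energy functionals}
Let $\gamma$ be $\theta$ or $\theta_t$, with volume $V_\gamma$. For $u,u'\in\cE(\gamma)=\cE(Y,\gamma)$, put $\gamma_u=\gamma+\ddb u$, $\MA_\gamma(u)=\gamma_u^n/V_\gamma$, and
$$E_\gamma(u)=\frac1{(n+1)V_\gamma}\sum_{j=0}^n\int u\,\gamma_u^j\wedge\gamma^{n-j},\qquad I(u,u')=\int(u-u')\big(\MA_\gamma(u')-\MA_\gamma(u)\big).$$
The energy of a probability measure $\nu$ is $E^*_\gamma(\nu)=\sup_u\big(E_\gamma(u)-\int u\,d\nu\big)$. For a smooth closed form $\tau$ with $-C\gamma\le\tau\le C\gamma$, put
$$R_{\gamma,\tau}(u)=\frac{n\int\tau\wedge\gamma^{n-1}}{V_\gamma}E_\gamma(u)-\frac1{V_\gamma}\sum_{j=0}^{n-1}\int u\,\tau\wedge\gamma_u^j\wedge\gamma^{n-1-j}.$$
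We call $u$ \emph{normalized} if $\sup u=0$. We use the following facts. For (P1)--(P3) see \cite[Sections 1 and 2]{BBEGZ} and \cite{BJ}, for (P4) see \cite{EGZ,DP}, and for (P5) see \cite{GZ,Di}.

\begin{itemize}
\item[(P1)] If $u\in\cE(\gamma)$ is normalized and $\nu=\MA_\gamma(u)$, then $e^{-u}\in L^p(\Omega)$ for all $p<\infty$, and
$$E^*_\gamma(\nu)=E_\gamma(u)-\int u\,d\nu,\qquad \frac{I(u,0)}{n+1}\le E^*_\gamma(\nu)\le I(u,0),\qquad |E_\gamma(u)|\le nE_\gamma^*(\nu)+C.$$
Also $E^*_\gamma(\nu)-E_\gamma(u')+\int u'd\nu\ge I(u,u')/(n+1)$ for $u'\in\cE(\gamma)$, and $I$ satisfies the triangle inequality up to a dimensional factor.

\item[(P2)] If $u_j,u$ are normalized and $I(u_j,u)\to0$, then $u_j\to u$ in $L^1$, the measures $\MA_\gamma(u_j)$ converge weakly to $\MA_\gamma(u)$ with convergence of $E^*_\gamma$, and $R_{\gamma,\tau}(u_j)\to R_{\gamma,\tau}(u)$.

\item[(P3)] A probability measure with $\Ent_\mu<\infty$ equals $\MA_\gamma(u)$ for a unique normalized $u\in\cE(\gamma)$. If $\Ent_\mu(\MA_\gamma(u_j))$ is bounded, then $I(u_j,u)\to0$ along a subsequence, for some $u\in\cE(\gamma)$.

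\item[(P4)] Let $\nu$ be a probability measure with density in $L^p(\Omega)$, $p>1$. Then $\MA_\gamma(u)=\nu$ has a unique normalized bounded solution, and $\|u\|_{L^\infty}$ is controlled by $p$ and the $L^p$ norm of the density. The bound is uniform when $\gamma$ is replaced by $\gamma+\varepsilon\omega_Y$, $0\le\varepsilon\le1$. The equation $\MA_\gamma(u)=e^{u/t}\nu$ also has a bounded solution.

\item[(P5)] Bounded $\gamma$-psh functions satisfy $\int_{\{u<u'\}}\gamma_{u'}^n\le\int_{\{u<u'\}}\gamma_u^n$. If $T_1,T_2$ are closed positive $(1,1)$-currents with bounded local potentials and $T_i^n\ge f_i\Omega$, then $(T_1+T_2)^n\ge(f_1^{1/n}+f_2^{1/n})^n\Omega$.
\end{itemize}

The definitions give $\cM(u)=\Ent_\mu(\MA_\theta(u))+R_{\theta,\chi}(u)$ and $R_{\theta,-\theta}(u)=E^*_\theta(\MA_\theta(u))$. Hence
\begin{equation}\label{eqn:R}
R_{\theta,\sigma}(u)=R_{\theta,\chi}(u)+E^*_\theta(\MA_\theta(u)).
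\end{equation}

We will also use the following interior regularity theorem \cite{LLZ}.
\begin{itemize}
\item[(R)] If a psh function is $C^{1,\alpha'}$ for every $\alpha'<1$ and its Monge-Amp\`ere measure has a positive H\"older continuous density, then it is locally $C^{2,\alpha}$ for some $\alpha>0$.
\end{itemize}

\subsubsection{Smooth approximating metrics}\label{sec:ref}
We apply the construction of Campana, Guenancia and P\u aun \cite{CGP,GP} to $\omega_Y$ and the components $\sS_i\not\subset Z$. It gives uniformly bounded smooth functions $\kappa_t,\Psi_t$ on $Y$ with the following properties.
\begin{itemize}
\item[(G1)] The form $\ho=\omega_Y+\ddb\kappa_t$ satisfies $\ho\ge c\,\omega_Y$. In coordinates adapted to these components it is uniformly equivalent to
$$\sum_{j\le m}(|z_j|^2+t)^{\beta_j-1}\sqrt{-1}dz_j\wedge d\bar z_j+\sum_{j>m}\sqrt{-1}dz_j\wedge d\bar z_j.$$
\item[(G2)] The function $Q_t=\log\big(\prod_{\sS_i\not\subset Z}(|s_i|^2+t)^{a_i}\,\Omega/\ho^n\big)$ is uniformly bounded. For a uniform $C$, the form $\Gamma_t=C\ho+\ddb\Psi_t$ is nonnegative, $\ddb Q_t\ge-\Gamma_t$, and the curvature of $\ho$ satisfies $\hat R(\xi,\bar\xi,\eta,\bar\eta)\ge-\Gamma_t(\xi,\bar\xi)|\eta|^2_{\ho}$.
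\end{itemize}
If $D=0$ one may take $\ho=\omega_Y$. The maps $z_j\mapsto(|z_j|^2+t)^{(\beta_j-1)/2}z_j$ make the metric in (G1) uniformly bi-Lipschitz to the Euclidean one. So $\ho$ satisfies the local Sobolev inequalities uniformly.

\subsection{A useful lemma}
The next lemma is the Aubin-Yau inequality \cite{Y}, with its third order remainder used to put one term in divergence form.

\begin{lemma}\label{lem:AY}
Let $\ho,g$ be K\"ahler metrics, $T=\tr_{\ho}g$ and $H=\log(g^n/\ho^n)$. Suppose $\hat R(\xi,\bar\xi,\eta,\bar\eta)\ge-\Gamma(\xi,\bar\xi)|\eta|_{\ho}^2$ for a form $\Gamma\ge0$. For a smooth function $u$, the field $\xi^i=T^{-1}\hat g^{i\bar j}u_{\bar j}$ satisfies $|\xi|_g\le|\na u|_g$, and
$$\Delta_g\log T\ge\dv_g\xi-\frac n4|\na u|_g^2+\frac{\Delta_{\ho}(H-u)}T-\tr_g\Gamma .$$
\end{lemma}

\begin{proof}
Take $\ho$-normal coordinates in which $g$ is diagonal at the given point, with eigenvalues $\lambda_i$. Yau's computation gives
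$$T\Delta_g\log T=\Delta_{\ho}H+L+\sum_{i<k}\hat R_{i\bar ik\bar k}\Big(\frac{\lambda_i}{\lambda_k}+\frac{\lambda_k}{\lambda_i}-2\Big),\qquad L=\sum_{i,j,k}\frac{|\partial_kg_{i\bar j}|^2}{\lambda_i\lambda_j}-\frac{|\na T|_g^2}T .$$
Since $\hat R_{i\bar ik\bar k}\ge-\min(\Gamma_{i\bar i},\Gamma_{k\bar k})$, the curvature sum is at least $-T\tr_g\Gamma$. From $T_i=\sum_k\partial_kg_{i\bar k}$ we get
$$L=\sum_{i,j,k}\frac1{\lambda_i\lambda_j}\Big|\partial_kg_{i\bar j}-\delta_{jk}\lambda_j\frac{T_i}T\Big|^2 .$$
Keep only the terms with $i=j$, and use $H_k=\sum_i\lambda_i^{-1}\partial_kg_{i\bar i}$ and Cauchy-Schwarz. This gives $nL\ge|\na(H-\log T)|^2_{\ho}$. Therefore
$$T\dv_g\xi=\Delta_{\ho}u+\langle\na(H-\log T),\na u\rangle_{\ho}\le\Delta_{\ho}u+L+\frac n4|\na u|^2_{\ho}.$$
Finally, $\lambda_i\le T$ gives both $|\na u|_{\ho}^2\le T|\na u|_g^2$ and $|\xi|_g\le|\na u|_g$.
\end{proof}

\section{Variational estimates}

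From here to the end of Section \ref{sec:holder}, $\varphi_*$ is a normalized minimizer of $\cM$ and $\nu_*=\MA_\theta(\varphi_*)$. Since $\cM$ is finite at the solution of $\MA_\theta(u)=\mu$, the measure $\nu_*$ has finite entropy. In this section we approximate $\varphi_*$ by solutions of a coupled system.

\subsection{The approximating functionals}
For a probability measure $\nu$ of finite entropy put
$$\cD_t(\nu)=\frac{E^*_{\theta_t}(\nu)-E^*_\theta(\nu)}t .$$
The following is a form of the differentiation formula of \cite{BJ}.

\begin{lemma}\label{lem:diff}
If $\nu=\MA_\theta(\varphi)$ has finite entropy, then
$$\cD_t(\nu)\ge R_{\theta,\sigma}(\varphi)-Ct\big(1+E^*_\theta(\nu)\big),\qquad \lim_{t\to0}\cD_t(\nu)=R_{\theta,\sigma}(\varphi),$$
where $C$ does not depend on $\nu$.
\end{lemma}

\begin{proof}
Let $(\gamma,\tau)$ be $(\theta,\sigma)$ or $(\theta_t,-\sigma)$, so that $\pm\tau\le2A\gamma$. Let $u\in\cE(\gamma)$ be the normalized potential of $\nu$. For $0\le r\le t$ put $u_r=(1-2Ar)u$. Then
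$$\gamma-r\tau+\ddb u_r=(1-2Ar)\gamma_u+r(2A\gamma-\tau)\ge0 .$$
Thus $E_{\gamma-r\tau}(u_r)$ and $R_{\gamma-r\tau,\tau}(u_r)$ are polynomials in $r$ divided by powers of $\int(\gamma-r\tau)^n$. The coefficients are bounded combinations of the integrals $\int u\,\gamma_u^i\wedge\gamma^j\wedge\tau^{n-i-j}$, which are $O(|E_\gamma(u)|)$ because $u\le0$. The derivative of $E_{\gamma-r\tau}(u_r)$ at $r=0$ is $R_{\gamma,\tau}(u)-2A\int u\,d\nu$. With $K=1+E^*_\gamma(\nu)$, (P1) now gives $|R_{\gamma,\tau}(u)|\le CK$ and
\begin{equation}\label{eqn:expand}
\begin{split}
E_{\gamma-t\tau}(u_t)-\int u_t\,d\nu&=E^*_\gamma(\nu)+tR_{\gamma,\tau}(u)+O(t^2K),\\
R_{\gamma-t\tau,\tau}(u_t)&=R_{\gamma,\tau}(u)+O(tK).
\end{split}
\end{equation}
The left side of the first line is at most $E^*_{\gamma-t\tau}(\nu)$. For $\gamma=\theta$ this proves the first assertion.

Now fix $\nu$ and take $\gamma=\theta_t$. The same inequality shows that $E^*_{\theta_t}(\nu)$ stays bounded, and that $\cD_t(\nu)\le R_{\theta,\sigma}(u_t)+O(t)$. By \eqref{eqn:expand} and the first assertion, $E_\theta(u_t)-\int u_t\,d\nu\ge E^*_\theta(\nu)-O(t)$. Hence $I(u_t,\varphi)\to0$ by (P1), and $R_{\theta,\sigma}(u_t)\to R_{\theta,\sigma}(\varphi)$ by (P2).
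\end{proof}

Let $t$ run through a sequence decreasing to $0$. By \cite{BK} there are smooth $(\theta+\omega_Y)$-psh functions $f_t$ decreasing to $\varphi_*$. Define
$$\mu_t=e^{-f_t}\prod_{\sS_i\not\subset Z}(|s_i|^2+t)^{a_i}\prod_{\sS_i\subset Z}|s_i|^{2a_i}\,\Omega,\qquad \cN_t(\nu)=\Ent_{\mu_t}(\nu)+\cD_t(\nu).$$
The measures $\mu_t$ increase to $e^{-\varphi_*}\mu$. By (P1), their densities are uniformly bounded in $L^{p_0}(\Omega)$ for some $p_0>1$, and $c\le\mu_t(Y)\le C$. As in \cite{CC2}, the weight $f_t$ serves to single out the given minimizer.

\begin{prop}\label{prop:system}
For small $t$ there are a bounded normalized $\theta$-psh function $\varphi_t$ and a bounded $\theta_t$-psh function $\psi_t$ such that
\begin{equation}\label{eqn:system}
\nu_t:=\MA_\theta(\varphi_t)=\MA_{\theta_t}(\psi_t)=e^{G_t}\mu_t,\qquad G_t=\frac{\psi_t-\varphi_t}t .
\end{equation}
Moreover $I(\varphi_t,\varphi_*)\to0$ and $\int(|G_t|+|\varphi_t|)\,d\nu_t\le C$.
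\end{prop}

\begin{proof}
{\bf Step 1.} We minimize $\cN_t$. Let $\nu=\MA_\theta(\varphi)$ have finite entropy. By Lemma \ref{lem:diff}, \eqref{eqn:R} and $\mu_t\le e^{-\varphi_*}\mu$,
$$\cN_t(\nu)\ge\cM(\varphi)+E^*_\theta(\nu)+\int\varphi_*\,d\nu-Ct\big(1+E^*_\theta(\nu)\big).$$
By (P1) we have $E^*_\theta(\nu)\le C+CI(\varphi,\varphi_*)$, and for small $t$ it follows that
\begin{equation}\label{eqn:lower}
\cN_t(\nu)\ge\cM(\varphi)+E_\theta(\varphi_*)+cI(\varphi,\varphi_*)-Ct .
\end{equation}
Since $\cM\ge\cM(\varphi_*)$, an upper bound for $\cN_t(\nu)$ bounds $I(\varphi,\varphi_*)$, then $|R_{\theta,\chi}(\varphi)|$, and then $\Ent_\mu(\nu)$. By (P2), (P3) and the weak lower semicontinuity of entropy, $\cN_t$ has a minimizer $\nu_t=\MA_\theta(\varphi_t)$.

The functions $\log|s_i|$ are $\nu_*$-integrable because $\nu_*$ has finite entropy. So monotone convergence and Lemma \ref{lem:diff} give $\cN_t(\nu_*)\to\cM(\varphi_*)+E_\theta(\varphi_*)$. Comparing with \eqref{eqn:lower}, we get $I(\varphi_t,\varphi_*)\to0$. In particular $\int|\varphi_t|\,d\nu_t\le C$ and $\cD_t(\nu_t)\ge-C$, and so $\Ent_{\mu_t}(\nu_t)\le C$.

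\smallskip
\noindent{\bf Step 2.} We derive the equation by a duality argument in the spirit of \cite{Be}. By (P1) and (P4) there is a bounded $\psi_t$ with
$$\nu':=\MA_{\theta_t}(\psi_t)=e^{(\psi_t-\varphi_t)/t}\mu_t,$$
and $\nu'$ has finite entropy. Put $e_0=\big(E_{\theta_t}(\psi_t)-E_\theta(\varphi_t)\big)/t$. Testing $E^*_\theta(\nu')$ with $\varphi_t$ gives $\cN_t(\nu')\le e_0$. Testing $E^*_{\theta_t}(\nu_t)$ with $\psi_t$ gives
$$\cN_t(\nu_t)\ge\Ent_{\mu_t}(\nu_t)-\int\frac{\psi_t-\varphi_t}t\,d\nu_t+e_0=\Ent_{\nu'}(\nu_t)+e_0 .$$
By minimality $\Ent_{\nu'}(\nu_t)\le0$, so $\nu_t=\nu'$. Then $\varphi_t$ is bounded by (P4). Finally $\int G_t\,d\nu_t=\Ent_{\mu_t}(\nu_t)\le C$ and $\int_{\{G_t<0\}}|G_t|e^{G_t}d\mu_t\le\mu_t(Y)$.
\end{proof}

We now drop the subscript $t$ from $\varphi_t,\psi_t,G_t,\nu_t$ when no limit is taken, and write
$$g=\theta+\ddb\varphi,\qquad g'=\theta_t+\ddb\psi,\qquad (V_t/V)^{1/n}=1+tk_t .$$
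Then $|k_t|\le A$, $k_t\to1-\bar S/n$, and
\begin{equation}\label{eqn:gg}
g'-g=t(\ddb G-\sigma),\qquad (g')^n=(1+tk_t)^ng^n .
\end{equation}

\subsection{Uniform estimates}
We use an auxiliary Monge-Amp\`ere equation, as in \cite{CC1}. For the system \eqref{eqn:system}, the comparison principle can replace their local maximum principle.

\begin{prop}\label{prop:C0}
We have $\|\varphi\|_{L^\infty}+\|\psi\|_{L^\infty}+\|G\|_{L^\infty}+\|f_t\|_{L^\infty}\le C$, and $\varphi_*$ is bounded.
\end{prop}

\begin{proof}
Put $L=A+1$ and $q=(1+G_++L|\varphi|)/m_0$, where $m_0$ is chosen so that $\int q\,d\nu=1$. By Proposition \ref{prop:system}, $1\le m_0\le C$. Let $u$ be the bounded normalized solution of $\MA_\theta(u)=q\nu$. For $\varepsilon\in(0,1)$ put $w=(\psi+t\varepsilon u)/(1+Lt)$. Then $(1+Lt)\theta_w\ge g'+t\varepsilon\theta_u$, so (P5) gives
$$\theta_w^n\ge\Big(\frac{1-At+t\varepsilon q^{1/n}}{1+Lt}\Big)^n\theta_\varphi^n .$$
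Consider the set
$$U=\Big\{\varphi<w-\frac{t\Lambda}{1+Lt}\Big\}=\{G+\varepsilon u-L\varphi>\Lambda\}.$$
On $U$ we have $q>\Lambda/m_0$. Choose $\Lambda=\Lambda(\varepsilon)$, independent of $t$, so that $\varepsilon q^{1/n}\ge A+L+1$ on $U$. The comparison principle then forces $\nu(U)=0$. Hence
$$G\le\Lambda(\varepsilon)-\varepsilon u\quad\text{almost everywhere.}$$
By the uniform Skoda estimate \cite{GZ}, $\int e^{-cu}\Omega\le C$ for all normalized $\theta$-psh $u$. So for a fixed small $\varepsilon$, the density of $\nu=e^G\mu_t$ is uniformly bounded in $L^{p_1}$ for some $p_1>1$. By (P4), $|\varphi|\le C$. Then $q\le C(1+|u|)$, so the density of $q\nu$ is uniformly bounded in $L^{p_2}$ for some $p_2>1$. Thus $|u|\le C$, and $G\le C$.

For the lower bound, let $u$ be the normalized solution of $\MA_\theta(u)=\mu_t/\mu_t(Y)$, which is uniformly bounded. Put $w=(1-Lt)\varphi+tu$. Then $\theta_t+\ddb w\ge(1-Lt)g+t\theta_u$, and so
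$$(\theta_t+\ddb w)^n\ge\Big(\frac{1-Lt+cte^{-G/n}}{1+At}\Big)^n(g')^n .$$
On $\{\psi<w-t\Lambda\}=\{G<u-L\varphi-\Lambda\}$ we have $G<C-\Lambda$. For a large uniform $\Lambda$, the comparison principle shows that this set is null. So $G\ge-C$, and $\psi=\varphi+tG$ is uniformly bounded.

Since $\varphi_t\to\varphi_*$ in $L^1$, the function $\varphi_*$ is bounded. The $f_t$ decrease to $\varphi_*$, so they are uniformly bounded.
\end{proof}

\section{Laplacian estimates}

In this section we show that $g$ and $g'$ are smooth away from $Z$, and we bound their traces in every $L^p$ uniformly in $t$.

\subsection{Smoothness of the approximating solutions}
The proof of the next lemma is that of \cite{Pa} and \cite[Appendix B]{BBEGZ}. We repeat it because we need an exponent that is independent of $t$.

\begin{lemma}\label{lem:smooth}
The currents $g,g'$ are smooth K\"ahler metrics on $Y\setminus Z$. There is $N_0$, independent of $t$, such that $g+g'\le C_te^{-N_0\rho}\omega_Y$.
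\end{lemma}

\begin{proof}
Fix $t$, and let $\gamma$ be $\theta$ or $\theta_t$. Write $\nu=e^{u_+-u_-}\omega_Y^n$, where
$$u_-=\frac\varphi t+f_t+\sum_{\sS_i\not\subset Z}|a_i|\log(|s_i|^2+t)+\sum_{\sS_i\subset Z,\ a_i<0}|a_i|\log|s_i|^2 .$$
Both $u_\pm$ are $\Gamma$-psh for $\Gamma=C\omega_Y+2\theta/t$. Also $e^{-u_-}\in L^p$ for some $p>1$, and $u_-\ge C\rho-C_t$. Take smooth $\Gamma$-psh functions $u^j_\pm$ decreasing to $u_\pm$. By \cite{Y} there are K\"ahler metrics $g_j=\gamma+j^{-1}\omega_Y+\ddb u_j$ with $\sup u_j=0$ and $g_j^n=c_je^{u^j_+-u^j_-}\omega_Y^n$. Here $c_j\to V_\gamma$, and $|u_j|\le C_t$ by (P4).

Let $T=\tr_{\omega_Y}g_j$. Every form $\Gamma'\ge0$ satisfies $\tr_{\omega_Y}\Gamma'\le T\tr_{g_j}\Gamma'$. Apply this to $\Gamma$ and to $\Gamma+\ddb u^j_-$. Lemma \ref{lem:AY}, with reference metric $\omega_Y$ and $u=0$, then gives
$$\Delta_{g_j}(\log T+u_-^j)\ge-C\tr_{g_j}\omega_Y-\frac4t\tr_{g_j}\theta .$$
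Since $2\gamma\ge\theta$, we have
$$\Delta_{g_j}(\rho-2u_j)\ge\tr_{g_j}\omega_Y-2n,\qquad \Delta_{g_j}(-2u_j)\ge\tr_{g_j}\theta-2n .$$
So for some $N$ independent of $t$, the function
$$w=\log T+u_-^j+N(\rho-2u_j)-8u_j/t$$
satisfies $\Delta_{g_j}w\ge\tr_{g_j}\omega_Y-C_t$ on $Y\setminus Z$. It attains its maximum on $Y\setminus Z$. At that point $\tr_{g_j}\omega_Y\le C_t$, and the equation gives $Te^{u_-^j}\le C_t$. Hence $w\le C_t$ everywhere, and $T\le C_te^{-u_--N\rho}\le C_te^{-N_0\rho}$.

A subsequence of $u_j$ converges locally uniformly on $Y\setminus Z$ to a bounded solution of $\MA_\gamma(u)=\nu$. By uniqueness, the bound holds for $g$ and $g'$. In particular $\varphi,\psi\in C^{1,\alpha'}_{\rm loc}(Y\setminus Z)$ for all $\alpha'<1$. Smoothness follows from (R), \eqref{eqn:system} and the classical Schauder estimates.
\end{proof}

\subsection{Integral estimates}
Let $T=\tr_{\ho}g$, with $\ho$ as in Section \ref{sec:ref}. On $Y\setminus Z$ we have
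$$H=\log\frac{g^n}{\ho^n}=G-f_t+Q_t+\sum_{\sS_i\subset Z}a_i\log|s_i|^2+\log V .$$
So $H\le C-C\rho$, and $H$ is uniformly bounded on compact subsets of $Y\setminus Z$. We apply Lemma \ref{lem:AY} and (G2), and treat $Q_t$ and $f_t$ as we treated $u_+^j$ and $u_-^j$ above. For any smooth function $u$ on an open subset of $Y\setminus Z$, this gives
\begin{equation}\label{eqn:AY}
\Delta_g(\log T+f_t+2\Psi_t)\ge\dv_g\xi-\frac n4|\na u|_g^2+\frac{\Delta_{\ho}(G-u)}T-C\tr_g\ho,\qquad|\xi|_g\le|\na u|_g .
\end{equation}
The same holds for $g'$ and $T'=\tr_{\ho}g'$. The next estimate is modeled on the $W^{2,p}$ estimate of \cite{CC1}.

\begin{prop}\label{prop:Lp}
For every compact $K\subset Y\setminus Z$ and every $p\ge1$,
$$\int_KT^p\big(1+|\na G|_g^2\big)\ho^n+\int_K(T')^p\big(1+|\na G|_{g'}^2\big)\ho^n\le C(K,p).$$
Consequently $\tr_g\ho$ and $\tr_gg'$ are uniformly bounded in every $L^p(K,\ho^n)$.
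\end{prop}

\begin{proof}
By \eqref{eqn:gg} and the inequality of arithmetic and geometric means,
$$\Delta_gG\ge-C\tr_g\ho-C,\qquad \Delta_{g'}(-G)\ge-C\tr_{g'}\ho-C .$$
We treat $g$, and put $\tilde G=G+\|G\|_{L^\infty}$. The proof for $g'$ is identical, with $\psi$ in place of $\varphi$ and $\tilde G=\|G\|_{L^\infty}-G$. We have
$$\Delta_g\tilde G^2\ge2|\na G|_g^2-C\tr_g\ho-C,\qquad \Delta_g(\rho+\kappa_t-2\varphi)\ge\tr_g\ho-2n .$$
For a large $N=N(p)>N_0$, put
$$w=\log T+f_t+2\Psi_t+(n+p)\tilde G^2+N(\rho+\kappa_t-2\varphi).$$
By \eqref{eqn:AY} with $u=G$,
$$\Delta_gw\ge\dv_g\xi+p|\na G|_g^2+\tr_g\ho-C .$$
By Lemma \ref{lem:smooth}, $w\to-\infty$ along $Z$. So $\Phi=(e^{pw}-\varepsilon)_+$ has compact support in $Y\setminus Z$. Multiplying by $\Phi$ and integrating by parts, we get
\begin{align*}
\int\Phi\big(p|\na G|_g^2+\tr_g\ho-C\big)g^n&\le p\int_{\{\Phi>0\}}e^{pw}\big(|\na w|_g|\na G|_g-|\na w|_g^2\big)g^n\\
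&\le\frac p4\int_{\{\Phi>0\}}(\Phi+\varepsilon)|\na G|_g^2\,g^n .
\end{align*}
For fixed $t$, $G$ is a difference of bounded quasi-psh functions. Hence $\int|\na G|_g^2g^n<\infty$ by the Chern-Levine-Nirenberg inequality. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{eqn:Lp}
\int e^{pw}\big(|\na G|_g^2+\tr_g\ho\big)g^n\le C\int e^{pw}g^n<\infty .
\end{equation}
For $N$ large we have $(\tr_g\ho)^{n-1}\ge Te^{-H}\ge ce^w$. Since $\int g^n=V$, H\"older's inequality and \eqref{eqn:Lp} give $\int e^{pw}g^n\le C$. On $K$ we have $e^w\ge cT$ and $|H|\le C$, which proves the estimate. The last statement follows from $\tr_g\ho\le e^{-H}T^{n-1}$ and $\tr_gg'\le T'\tr_g\ho$.
\end{proof}

\section{Gradient estimates}\label{sec:grad}

In this section we prove Theorem \ref{thm:1}. The argument is local. Fix a point of $Y\setminus Z$ and a coordinate ball $B_0\Subset Y\setminus Z$ centered there, with coordinates adapted to $\sS$. All balls below are concentric with $B_0$ and relatively compact in it. Norms, derivatives and integrals refer to $g$, whose volume form is uniformly equivalent to $\ho^n$ on $B_0$. A fixed cut-off function $\eta$ satisfies $|\na\eta|^2\le C\tr_g\ho$, so $|\na\eta|$ is uniformly bounded in every $L^p$.

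Choose smooth potentials $u_\theta,u_\sigma$ of $\theta,\sigma$ near $\overline{B_0}$, and define
\begin{equation}\label{eqn:v}
v=v_t=G-u_\sigma-k_t(u_\theta+\varphi).
\end{equation}
This function is uniformly bounded. The functions $f_t$ and $\log(|s_i|^2+t)$ are uniformly quasi-psh, and $a_i<0$ for $\sS_i\not\subset Z$. So \eqref{eqn:system} gives $\ric(g)\ge-\ddb G-C\omega_Y$, and hence
\begin{equation}\label{eqn:ric}
\ric(g)\ge-\ddb v-\lambda g,\qquad \lambda=C(1+\tr_g\ho).
\end{equation}

\subsection{Estimates for the Ricci potential}
We first show that $v$ is harmonic up to an error of order $t$.

\begin{lemma}\label{lem:defect}
On every ball $B$ we have $\|\Delta v\|_{L^1(B)}\le Ct$ and $\|\ddb v\|_{L^2(B)}\le Ct^{-1/8}$.
\end{lemma}

\begin{proof}
Put $a=(1+tk_t)g$ and $b=g'$. By \eqref{eqn:gg}, $a^n=b^n$ and $b-a=t\ddb v$. The eigenvalues $x_i$ of $b$ with respect to $a$ have product $1$. So
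\begin{equation}\label{eqn:delta}
\delta:=\tr_ab-n=t\Delta_av=\sum_i(x_i-1-\log x_i)\ge\frac{\sum_i(x_i-1)^2}{2\tr_ab}.
\end{equation}
Let $\Xi=\sum_{i=0}^{n-2}(n-1-i)\,a^{n-2-i}\wedge b^i$, a closed positive form. We have
$$0=b^n-a^n=n(b-a)\wedge a^{n-1}+(b-a)^2\wedge\Xi .$$
Therefore
$$\delta\,a^n=-t^2(\ddb v)^2\wedge\Xi=t^2\,\ddb\big(\sqrt{-1}\partial v\wedge\bar\partial v\big)\wedge\Xi .$$
Multiply by a cut-off function equal to $1$ on $B$ and integrate by parts twice. This gives
$$\int_B\delta\,a^n\le Ct^2\int_{B_0}\omega_Y\wedge\sqrt{-1}\partial v\wedge\bar\partial v\wedge\Xi .$$
We claim that the last integral is bounded. By Cauchy-Schwarz we may treat the terms of \eqref{eqn:v} separately. The contributions of $u_\sigma$ and $u_\theta+\varphi$ are bounded by the Chern-Levine-Nirenberg inequality and Proposition \ref{prop:C0}. The contribution of $G$ is at most
$$C\int_{B_0}\big(T^{n-2}+(T')^{n-2}\big)|\na G|^2_{\ho}\le C\int_{B_0}\big(T^{n-1}|\na G|^2_g+(T')^{n-1}|\na G|^2_{g'}\big)\le C$$
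by Proposition \ref{prop:Lp}. So $\int_B\delta\le Ct^2$, which is the first estimate. Since $\delta\le\tr_ab$, \eqref{eqn:delta} and Proposition \ref{prop:Lp} give
$$t^2\int_B|\ddb v|^2\le C\int_B\delta\tr_ab\le C\Big(\int_B\delta\Big)^{7/8}\Big(\int_B(\tr_ab)^9\Big)^{1/8}\le Ct^{7/4}.\qedhere$$
\end{proof}

\subsection{Linear estimates}
By \eqref{eqn:ric} and Lemma \ref{lem:defect}, the Bochner formula for $g$ loses only a small power of $t$.

\begin{lemma}\label{lem:H2}
Let $B'\Subset B$, and let $y$ be smooth on $B$ with $\|y\|_{L^\infty(B)}+\|\Delta y\|_{L^2(B)}\le1$. Then
$$\|\na^2y\|_{L^2(B')}+\|\na y\|^2_{L^4(B')}\le Ct^{-1/8}.$$
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off function in $B$ equal to $1$ on $B'$. Put $I_1=\int\eta^4|\na^2y|^2$ and $I_2=\int\eta^4|\na y|^4$. Multiply the Bochner inequality
$$\Delta|\na y|^2\ge|\na^2y|^2+2\langle\na\Delta y,\na y\rangle-\big(|\ddb v|+\lambda\big)|\na y|^2$$
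by $\eta^4$, and integrate by parts on the left and in the middle term on the right. By Young's inequality and Lemma \ref{lem:defect},
$$I_1\le C\int_B(\Delta y)^2+C\int\big(|\na\eta|^2+|\ddb v|+\lambda\big)\eta^2|\na y|^2\le C+Ct^{-1/8}I_2^{1/2}.$$
On the other hand,
$$I_2=-\int y\dv\big(\eta^4|\na y|^2\na y\big)\le CI_1^{1/2}I_2^{1/2}+C\|\na\eta\|_{L^4}I_2^{3/4},$$
so $I_2\le CI_1+C$. The two inequalities give $I_1+I_2\le Ct^{-1/4}$.
\end{proof}

The next lemma is a mean value inequality that allows errors which are small only in weak norms.

\begin{lemma}\label{lem:mean}
Let $\lambda=\Lambda(1+\tr_g\ho)$. Let $B$ be a ball that is sufficiently small in terms of $\Lambda$, and let $B'\Subset B$. Suppose $u\ge0$ is smooth and satisfies weakly on $B$
$$\Delta u+\lambda u\ge\dv(\xi_0+\xi_1)-e,$$
where $\xi_0,\xi_1,e$ are bounded and measurable. Put $\varepsilon=\|e\|_{L^1(B)}+t^{-1/16}\|\xi_1\|_{L^{4/3}(B)}$. Then
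$$\|(u-C)_+\|_{L^1(B')}\le C\varepsilon,$$
where $C$ depends on $\Lambda,B,B'$ and on an upper bound for $\|u\|_{L^1(B)}+\|\xi_0\|_{L^\infty(B)}+\varepsilon$.
\end{lemma}

\begin{proof}
Combine the $L^q$ Sobolev inequality of $\ho$, for $q<2$ close to $2$, with $|\na\zeta|_{\ho}\le T^{1/2}|\na\zeta|$ and Proposition \ref{prop:Lp}. This gives an exponent $q_*>2$ such that
$$\|\zeta\|_{L^{q_*}}\le C\|\na\zeta\|_{L^2}\qquad\text{for all }\zeta\in C^1_c(B_0).$$
Since $\lambda$ is uniformly bounded in every $L^p$, we get $\int\lambda\zeta^2\le\frac12\int|\na\zeta|^2$ for $\zeta$ supported in a small ball $B$. Hence the Dirichlet problem for $\mathcal L=\Delta+\lambda$ on $B$ is uniquely solvable. Moser iteration needs only this Sobolev inequality and the $L^p$ bounds for $\lambda$ and for the gradients of cut-off functions (see \cite{Tr}). It gives, uniformly in $t$:
\begin{itemize}
\item[(a)] if $\mathcal Ly=k+\dv\xi$ with $y\in W^{1,2}_0(B)$, then $|y|\le C(\|k\|_{L^\infty}+\|\xi\|_{L^\infty})$;
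\item[(b)] if $\mathcal Ly\ge0$ on $B''$, where $B'\Subset B''\Subset B$, then $\sup_{B'}y\le C\|y\|_{L^1(B'')}$.
\end{itemize}
Solve $\mathcal Ly_0=\dv\xi_0$ and $\mathcal Ly_1=\dv(1_{B''}\xi_1)-1_{B''}e$ in $W_0^{1,2}(B)$. By (a), $|y_0|\le C$.

We estimate $y_1$ by duality. For $k\in C_c^\infty(B)$ with $|k|\le1$, solve $\mathcal L\zeta=k$ in $W^{1,2}_0(B)$. By (a), $|\zeta|\le C$, and so $\|\Delta\zeta\|_{L^2}\le C$. Lemma \ref{lem:H2} gives $\|\na\zeta\|_{L^4(B'')}\le Ct^{-1/16}$. Therefore
$$\Big|\int_By_1k\Big|\le\int_{B''}\big(|\xi_1||\na\zeta|+|e||\zeta|\big)\le C\varepsilon,$$
that is, $\|y_1\|_{L^1(B)}\le C\varepsilon$. Applying (b) to $u-y_0-y_1$, we get $u\le C+y_1$ on $B'$.
\end{proof}

\subsection{Comparison with harmonic functions}

\begin{prop}\label{prop:grad}
There are a ball $B$ and a constant $C$ such that
$$\|(|\na v|-C)_+\|_{L^2(B)}\le Ct^{1/12},\qquad \|(\log T-C)_+\|_{L^1(B)}\le Ct^{1/48}.$$
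\end{prop}

\begin{proof}
{\bf Step 1.} On a ball $B_1$, let $h$ solve
$$\Delta h=0\ \text{ in }B_1,\qquad h=v\ \text{ on }\partial B_1,$$
and put $w=v-h$. By the maximum principle $|h|\le C$. By Lemma \ref{lem:defect},
\begin{equation}\label{eqn:w}
\int_{B_1}|\na w|^2=-\int_{B_1}w\,\Delta v\le Ct .
\end{equation}
On a small ball $B_2\Subset B_1$, the Caccioppoli inequality and Lemma \ref{lem:H2} give
\begin{equation}\label{eqn:h}
\|\na h\|_{L^2(B_2)}\le C,\qquad \|\na^2h\|_{L^2(B_2)}+\|\na h\|_{L^4(B_2)}^2\le Ct^{-1/8}.
\end{equation}

\smallskip
\noindent{\bf Step 2.} We apply the Bochner formula to $P=e^{h/2}|\na h|^2$. The weight $e^{h/2}$ is the one used in \cite{CC1}. We compute in a unitary frame and sum over repeated indices. Since $h$ is harmonic,
$$e^{-h/2}\Delta P=|\na^2h|^2+\ric_{k\bar i}h_{\bar k}h_i+\Re\big(h_{ik}h_{\bar i}h_{\bar k}\big)+h_{k\bar i}h_{\bar k}h_i+\tfrac14|\na h|^4 .$$
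Insert \eqref{eqn:ric} with $v=h+w$. The two terms $h_{k\bar i}h_{\bar k}h_i$ cancel, and we obtain
$$e^{-h/2}\Delta P\ge\Sigma-\lambda|\na h|^2-w_{k\bar i}h_{\bar k}h_i,\qquad \Sigma=\sum_{i,k}\Big(\big|h_{ik}+\tfrac12h_ih_k\big|^2+|h_{k\bar i}|^2\Big).$$
Moreover $e^{-h/2}P_k=(h_{ik}+\frac12h_ih_k)h_{\bar i}+h_{k\bar i}h_i$, so $|\na P|^2\le2e^{h/2}P\,\Sigma$. Hence $U=\sqrt{1+P}$ satisfies
$$\Delta U=\frac{\Delta P}{2U}-\frac{|\na P|^2}{4U^3}\ge-\lambda U-\Theta^{k\bar i}w_{k\bar i},\qquad \Theta^{k\bar i}=\frac{e^{h/2}h_{\bar k}h_i}{2U}.$$
Since $h$ is bounded, we have $|\Theta|\le C|\na h|$ and $|\na \Theta|+|\bar\na \Theta|\le C(|\na^2h|+|\na h|^2)$. Moving one derivative off $w$, we get
$$\Delta U+\lambda U\ge\dv\xi_1-e,\qquad |\xi_1|\le C|\na h||\na w|,\qquad |e|\le C\big(|\na^2h|+|\na h|^2\big)|\na w| .$$
By \eqref{eqn:w} and \eqref{eqn:h}, $\|U\|_{L^1(B_2)}\le C$ and
$$\|e\|_{L^1(B_2)}+t^{-1/16}\|\xi_1\|_{L^{4/3}(B_2)}\le Ct^{1/2-1/8}=Ct^{3/8}.$$
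Lemma \ref{lem:mean} gives $\|(U-C)_+\|_{L^1(B_3)}\le Ct^{3/8}$ for $B_3\Subset B_2$. Interpolating with $\|U\|_{L^4(B_2)}\le Ct^{-1/16}$, we get
$$\|(U-C)_+\|_{L^2(B_3)}\le C\big(t^{3/8}\big)^{1/3}\big(t^{-1/16}\big)^{2/3}=Ct^{1/12}.$$
As $|\na v|\le CU+|\na w|$, the first estimate follows on $B_3$.

\smallskip
\noindent{\bf Step 3.} We now have $|\na v|\le C+\vartheta$, where $\vartheta\ge0$ and $\|\vartheta\|_{L^2(B_3)}\le Ct^{1/12}$. Apply \eqref{eqn:AY} with $u=v$. Since $\ddb(G-v)=\sigma+k_tg$ and $T\ge ne^{H/n}\ge c$, we have $\Delta_{\ho}(G-v)\ge-CT$. For a large uniform $C_1$, the function $U'=\log T+f_t+2\Psi_t+C_1$ is at least $1$. It is bounded in $L^1$ and satisfies
$$\Delta U'+C(1+\tr_g\ho)U'\ge\dv(\xi_0+\xi_1)-n\vartheta^2,\qquad|\xi_0|\le C,\quad|\xi_1|\le\vartheta .$$
On a smaller ball, Lemma \ref{lem:mean} applies with $\varepsilon\le Ct^{1/6}+Ct^{1/12-1/16}\le Ct^{1/48}$. This gives the second estimate.
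\end{proof}

\subsection{Convergence of $\varphi_t$}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Put $\omega=\theta+\ddb\varphi_*$. By Proposition \ref{prop:Lp}, on compact subsets of $Y\setminus\sS$ the functions $\varphi_t$ are bounded in every $W^{2,p}$, and the $G_t$ are bounded in $W^{1,2}$. So $\varphi_t\to\varphi_*$ locally uniformly there. Along a subsequence, $G_t$ converges almost everywhere to a function $G_*\in L^\infty(Y)$. By (P2) and dominated convergence in \eqref{eqn:system},
$$\omega^n=Ve^F\mu,\qquad F=G_*-\varphi_*\in L^\infty(Y).$$

Let $B$ be the ball of Proposition \ref{prop:grad} around any point of $Y\setminus Z$. On $B$, the $v_t$ converge boundedly almost everywhere to
\begin{equation}\label{eqn:vstar}
v_*=F+\varphi_*-u_\sigma-(1-\bar S/n)(u_\theta+\varphi_*).
\end{equation}
By Proposition \ref{prop:grad}, both $T$ and $|\na v_t|_{\ho}\le T^{1/2}|\na v_t|_g$ are at most a fixed constant, outside sets whose measure tends to $0$. By Propositions \ref{prop:Lp} and \ref{prop:grad}, both are bounded in $L^{3/2}$. So these exceptional sets do not contribute to weak limits. Since $\ho\le C\omega_\beta$, we conclude that
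\begin{equation}\label{eqn:limit}
\omega\le C\omega_\beta,\qquad|\na v_*|_{\omega_\beta}\le C\qquad\text{on }B\setminus\sS .
\end{equation}
Thus, locally on $B\setminus\sS$, $\varphi_*$ is $C^{1,\alpha'}$ for all $\alpha'<1$ and $F$ is Lipschitz. By (R), $\varphi_*$ is locally $C^{2,\alpha}$ there.

Let $\zeta\in C_c^\infty(B\setminus\sS)$. By Lemma \ref{lem:defect},
$$n\int v_t\,\ddb\zeta\wedge g^{n-1}=\int\zeta\,\Delta_gv_t\;g^n\longrightarrow0 .$$
On the support of $\zeta$, the forms $g^{n-1}$ are bounded in $L^2$ and converge weakly to $\omega^{n-1}$. Hence the locally Lipschitz function $v_*$ is a weak solution of $\Delta_\omega v_*=0$. This is a divergence form equation with H\"older coefficients, so $v_*$ and $F$ are locally $C^{1,\alpha}$. Applying the classical Schauder estimates to the two equations in turn shows that $\varphi_*$ and $F$ are smooth on $B\setminus\sS$. Finally, $\Delta_\omega v_*=0$ and \eqref{eqn:vstar} give
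$$\Delta_\omega F=-(n-\tr_\omega\theta)+\tr_\omega(\chi-\theta)+n-\bar S=\tr_\omega\chi-\bar S.\qedhere$$
\end{proof}

\section{H\"older estimates along the divisor}\label{sec:holder}

We keep the notation of the last proof, with $\sS\cap B=\{z_1\cdots z_m=0\}$. The function $H=\log(\omega^n/\omega_\beta^n)$ differs from $F$ by a smooth function. By \eqref{eqn:vstar} and \eqref{eqn:limit}, on $B\setminus\sS$ we have
\begin{equation}\label{eqn:equiv}
\Lambda^{-1}\omega_\beta\le\omega\le\Lambda\omega_\beta,\qquad|\na v_*|\le C,\qquad|\ddb(H-v_*)|\le C .
\end{equation}
In this section, $\na$ and pointwise norms refer to the flat metric $\omega_\beta$. For $j\le m$ put $r_j=|z_j|^{\beta_j}$ and $\epsilon_j=dr_j+\sqrt{-1}\beta_jr_j\,d\arg z_j$. For $j>m$ put $\epsilon_j=dz_j$.

Conical Evans-Krylov estimates appear in \cite{GP} for smooth data and in \cite{CW} for a smooth divisor. We need the following version. Its proof combines the recentering of \cite{GS} with a weak Harnack argument of a type familiar from the Evans-Krylov theorem (compare \cite{CS}) and from the theory of harmonic maps.

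\begin{prop}\label{prop:EK}
For some $\alpha>0$, the coefficients $\omega_{j\bar k}$ of $\omega$ in the frame $\{\epsilon_j\}$ belong to $C^{0,\alpha}_\beta$ near the origin.
\end{prop}

\begin{proof}
{\bf Step 1.} The model space is a product of two-dimensional flat cones and planes. Let $P(x,r)$ be the product of the metric discs of radius $r$ about the components of $x$. Call a form $a$ on $P(x,r)\setminus\sS$ \emph{admissible} if it is parallel and $\Lambda^{-1}\omega_\beta\le a\le\Lambda\omega_\beta$. For such $a$, the function
$$d_a=\tr_a\omega-\log(\omega^n/a^n)-n$$
is comparable to $|\omega-a|^2$. In flat coordinates, Yau's identity gives
$$\Delta_\omega d_a\ge c|\na\omega|^2+\Delta_aH-\Delta_\omega H .$$
We have $\Delta_av_*=\dv_\omega(a^{i\bar j}\partial_{\bar j}v_*\,\partial_i)-\langle\na H,\na v_*\rangle_a$, and $|\na H|\le C|\na\omega|$. So \eqref{eqn:equiv} and $\Delta_\omega v_*=0$ yield
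\begin{equation}\label{eqn:da}
\Delta_\omega d_a\ge c|\na\omega|^2+\dv_\omega\xi-C,\qquad|\xi|\le C .
\end{equation}
The set $\sS$ has zero capacity, and $|\na d_a|\le C|\na\omega|$. Testing \eqref{eqn:da} with squares of cut-off functions vanishing near $\sS$ shows that $\na\omega$ is locally square integrable across $\sS$, and then that \eqref{eqn:da} holds weakly across $\sS$. In the coordinates $|z_j|^{\beta_j-1}z_j$, the operator $\Delta_\omega$ is uniformly elliptic in divergence form. So the De Giorgi-Nash-Moser estimates \cite[Chapter 4]{HL} apply.

\smallskip
\noindent{\bf Step 2.} Fix $x\notin\sS$ near the origin and put
$$o(r)=\inf_a\ \sup_{P(x,r)\setminus\sS}d_a,$$
where $a$ ranges over the forms admissible on $P(x,r)$. This function is bounded and nondecreasing.

Fix $K=K(\beta)$ so large that, whenever $r_j(x)\ge Kr$, the $j$-th factor of $P(x,32r)$ is a Euclidean disc avoiding the vertex. Call $r$ \emph{good} if each $j\le m$ satisfies $r_j(x)\le r$ or $r_j(x)\ge Kr$. Among the radii $32^{-k}$, the number that are not good is bounded independently of $x$. For a small good $r$, let $J=\{j\le m:r_j(x)\le r\}$. Let $\hat x$ be obtained from $x$ by setting $z_j=0$ for $j\in J$, and write $\hat P_s=P(\hat x,s)$. Then
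$$P(x,r)\subset\hat P_{2r}\subset\hat P_{16r}\subset P(x,32r).$$

Let $a$ be admissible on $P(x,32r)$, and let $M$ be the supremum of $d_a$ there. The weak Harnack inequality for $M-d_a$ gives
$$\avg_{\hat P_{8r}}\,(M-d_a)\le C\big(M-o(r)+r\big).$$
Take a product $\eta$ of radial cut-off functions, supported in $\hat P_{8r}$ and equal to $1$ on $\hat P_{4r}$. Because of the recentering, $|\na\eta|\le C/r$ and $|\ddb\eta|\le C/r^2$. Test \eqref{eqn:da} with $\eta$, move both derivatives onto $\eta$, and take the infimum over $a$. We obtain
\begin{equation}\label{eqn:energy}
r^2\avg_{\hat P_{4r}}|\na\omega|^2\le C\big(o(32r)-o(r)+r\big).
\end{equation}

Now express $\omega$ on $\hat P_{4r}$ in the flat coordinates $z_j^{\beta_j}$ ($j\le m$) and $z_j$ ($j>m$). An off-diagonal coefficient with an index $j\in J$ has monodromy $e^{\pm2\pi\sqrt{-1}\beta_j}\ne1$ around $\{z_j=0\}$. By Wirtinger's inequality on circles, its mean square is at most $Cr^2\avg|\na\omega|^2$. The other coefficients are single valued and satisfy the usual Poincar\'e inequality. Define $a'$ by replacing the former coefficients by $0$ and the latter by their means. Then $a'$ is admissible, since it is block diagonal and its blocks are averages of principal submatrices of $\omega$. The local maximum principle for $d_{a'}$ gives
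$$o(r)\le\sup_{\hat P_{2r}}d_{a'}\le C\avg_{\hat P_{4r}}d_{a'}+Cr\le Cr^2\avg_{\hat P_{4r}}|\na\omega|^2+Cr .$$
With \eqref{eqn:energy}, this gives $o(r)\le\frac C{C+1}o(32r)+r$ for good $r$. At the other radii we use monotonicity. Iterating, we find $\alpha\in(0,1)$ such that $o(r)\le Cr^{2\alpha}$, uniformly in $x$.

\smallskip
\noindent{\bf Step 3.} Thus on each $P(x,r)$ there is a parallel form $a$ with $|\omega-a|\le Cr^\alpha$. If $j\le m$ and $r=2r_j(x)$, monodromy forces $a_{j\bar k}=0$ for $k\ne j$. Hence
\begin{equation}\label{eqn:off}
|\omega_{j\bar k}|\le Cr_j^\alpha\qquad(j\le m,\ k\ne j).
\end{equation}
Let $x,y$ be at distance $d$, and take $a$ on $P(x,2d)$. If $j=k$ or $j,k>m$, the coefficient $a_{j\bar k}$ in the frame $\{\epsilon_j\}$ is constant. So $|\omega_{j\bar k}(x)-\omega_{j\bar k}(y)|\le Cd^\alpha$. Otherwise, let $s$ be the least value of $r_i(x)$ over $i\in\{j,k\}$ with $i\le m$.

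\noindent$\bullet$ If $s\le Kd$, the same bound follows from \eqref{eqn:off}.

\noindent$\bullet$ If $s>Kd$, then $a_{j\bar k}$ has constant modulus, at most $Cs^\alpha$, and its argument varies by at most $Cd/s$ on $P(x,2d)$. So $|\omega_{j\bar k}(x)-\omega_{j\bar k}(y)|\le Cd^\alpha+Cs^{\alpha-1}d\le Cd^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The equivalence of the metrics is \eqref{eqn:equiv}. Decrease $\alpha$ so that $\alpha<\beta_j^{-1}-1$ for all $j$. Then smooth $(1,1)$-forms have $C^{0,\alpha}_\beta$ coefficients in the frame $\{\epsilon_j\}$. We use two results of Guo and Song \cite[Corollary 1.1 and Theorem 1.2]{GS}.
\begin{itemize}
\item[(i)] A continuous function that is $C^2$ off $\sS$ and has $\omega_\beta$-Laplacian in $C^{0,\alpha}_\beta$ is locally in $C^{2,\alpha}_\beta$.
\item[(ii)] Suppose a K\"ahler metric is equivalent to $\omega_\beta$ and has a potential in $C^{2,\alpha}_\beta$. Then the Dirichlet problem for its Laplacian on an $\omega_\beta$-ball about the origin, with $C^{0,\alpha}_\beta$ right side and continuous boundary values, has a continuous solution that is locally in $C^{2,\alpha}_\beta$.
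\end{itemize}
The bounded function $\varphi_*$ has bounded $\omega_\beta$-Laplacian, so it is continuous by the De Giorgi-Nash-Moser estimates. By Proposition \ref{prop:EK} and (i), both $\varphi_*$ and $u_\theta+\varphi_*$ lie in $C^{2,\alpha}_\beta$ near the origin.

By \eqref{eqn:vstar} and \eqref{eqn:limit}, $F$ extends continuously across $\sS$. Also $\tr_\omega\chi-\bar S\in C^{0,\alpha}_\beta$. On a small ball, let $\tilde F$ be the solution given by (ii) with this right side and with boundary values $F$. Apply the maximum principle to $\pm(F-\tilde F)+\varepsilon\sum_{j\le m}\log|z_j|^2$ and let $\varepsilon\to0$. This gives $F=\tilde F$.
\end{proof}

\section{Existence of singular cscK metrics}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Under either hypothesis there is a normalized minimizing sequence $u_j$ with $I(u_j,0)\le C$. By (P1), $R_{\theta,\chi}(u_j)$ is bounded, and hence so is $\Ent_\mu(\MA_\theta(u_j))$. By (P2), (P3) and the lower semicontinuity of entropy, a subsequence converges to a minimizer of $\cM$. Theorem \ref{thm:1} applies to it.
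\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
Since $K_X+D$ is nef, for each $\varepsilon>0$ we can choose the hermitian metric so that $\omega_X=-\chi+\varepsilon\omega_0$ is K\"ahler. Then $\chi=-\theta+\varepsilon\pi^*\omega_0$ on $Y$. Put
$$c_\varepsilon=\frac{n\varepsilon}V\int_X\omega_0\wedge\omega_X^{n-1}.$$
We have $c_\varepsilon\to0$ as $\varepsilon\to0$, because $V\to(K_X+D)^n>0$. Let $u$ be normalized and $\nu=\MA_\theta(u)$. Since $u\le0$, $\omega_0>0$ and $\Ent_\mu\ge0$, (P1) gives
$$\cM(u)\ge R_{\theta,-\theta}(u)+R_{\theta,\varepsilon\pi^*\omega_0}(u)\ge E^*_\theta(\nu)+c_\varepsilon E_\theta(u)\ge(1-nc_\varepsilon)E^*_\theta(\nu)-C_\varepsilon .$$
So $\cM$ is coercive for small $\varepsilon$, and Corollary \ref{cor:1} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} R. Berman, \emph{A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv. Math. 248 (2013).

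\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{BM} E. Bierstone and P. Milman, \emph{Resolution except for minimal singularities I}, Adv. Math. 231 (2012).

\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{Measures of finite energy in pluripotential theory: a synthetic approach}, arXiv:2307.01697.

\bibitem{BJT} S. Boucksom, M. Jonsson and A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv preprint, 2024.

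\bibitem{CS} L. Caffarelli and L. Silvestre, \emph{On the Evans-Krylov theorem}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem{CGP} F. Campana, H. Guenancia and M. P\u aun, \emph{Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{CC1} X. X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I): a priori estimates}, J. Amer. Math. Soc. 34 (2021).

\bibitem{CC2} X. X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem{CW} X. X. Chen and Y. Wang, \emph{$C^{2,\alpha}$-estimate for Monge-Amp\`ere equations with H\"older-continuous right hand side}, arXiv:1406.5825.

\bibitem{DP} J.-P. Demailly and N. Pali, \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).

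\bibitem{Di} S. Dinew, \emph{An inequality for mixed Monge-Amp\`ere measures}, Math. Z. 262 (2009).

\bibitem{Do} S. K. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, in: Essays in mathematics and its applications, Springer, 2012.

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{GP} H. Guenancia and M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).

\bibitem{GS} B. Guo and J. Song, \emph{Schauder estimates for equations with cone metrics, II}, arXiv preprint, September 2018; Anal. PDE 17 (2024). Numbering follows the preprint.

\bibitem{HL} Q. Han and F. Lin, \emph{Elliptic partial differential equations}, 2nd ed., Courant Lecture Notes 1, 2011.

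\bibitem{HW} J. Hultgren and D. Witt Nystr\"om, \emph{Coupled K\"ahler-Einstein metrics}, Int. Math. Res. Not. (2019).

\bibitem{LLZ} C. Li, J. Li and X. Zhang, \emph{A $C^{2,\alpha}$ estimate of the complex Monge-Amp\`ere equation}, J. Funct. Anal. 275 (2018); arXiv:1705.08634.

\bibitem{PT} C.-M. Pan and T. D. T\^o, \emph{Weighted cscK metrics on singular varieties}, arXiv preprint, 2024.

\bibitem{PTT} C.-M. Pan, T. D. T\^o and A. Trusiani, \emph{Singular cscK metrics on smoothable varieties}, arXiv preprint, 2023.

\bibitem{Pa} M. P\u aun, \emph{Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem{Ru} Y. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces}, arXiv preprint, 2024.

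\bibitem{Tr} N. Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Rational Mech. Anal. 42 (1971).

\bibitem{Wa} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chin. Ann. Math. Ser. B 27 (2006).

\bibitem{Y} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{Zha} K. Zhang, \emph{The Ricci iteration towards cscK metrics}, arXiv preprint, 2023.

\bibitem{Zhe} K. Zheng, \emph{Existence of constant scalar curvature K\"ahler cone metrics, properness and geodesic stability}, arXiv:1803.09506.

\end{thebibliography}
\end{document}
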